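\documentclass[11pt]{article}

\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{booktabs}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ALG}{\operatorname{ALG}}
\newcommand{\OPT}{\operatorname{OPT}}
\newcommand{\OPTS}{\operatorname{OPT}_{\mathrm{St}}}
\newcommand{\LP}{\operatorname{LP}}
\newcommand{\E}{\mathbb{E}}

\title{Capacitated Minimum Spanning Trees with Per-Cluster Savings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The capacitated minimum spanning tree problem asks for a cheapest tree
joining clients in a metric space to a root, subject to a total demand of
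at most one in each subtree hanging from the root. In general metrics, the
best known approximation ratios have been those of Altinkemer and Gavish
from 1988: $4$ for arbitrary demands and $3$ for equal demands.
We give a deterministic polynomial-time algorithm with ratio $7/3$ for
arbitrary demands and $2$ for equal demands. It computes one forest by
matroid intersection, turns each component into a path, and cuts the paths
with one shifted grid. The cost of the cuts has a negative term for each
component, and the forest is optimized with that saving included.
Both ratios hold against the linear relaxation with fractional capacity
cuts. For equal demands, this shows that the integrality gap of the
relaxation is exactly $2$. For capacitated multicast tree routing, where
trees may overlap and use Steiner vertices, we obtain ratio $2.70$ for
equal demands and $2.82$ for arbitrary demands.
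\end{abstract}

\section{Introduction}
\label{sec:introduction}

A centralized network connects its clients to a common root through lines
of limited capacity. Nearby clients can share a line as long as their
demands fit. The designer must therefore pack the clients into groups and
connect each group cheaply. This task has been studied since the work of
Esau and Williams~\cite{esau1966}, and it is NP-hard even when all demands
are equal~\cite{papadimitriou1978}.

We consider the metric \emph{capacitated minimum spanning tree problem}
(CMST). Client $v$ has a demand $s_v\in[0,1]$ and lies at distance $d_v$
from the root $r$. A spanning tree is feasible if each component left by
deleting $r$ has demand at most one. The objective is the length of the
tree.

The classical algorithm of Altinkemer and Gavish~\cite{altinkemer1988}
treats connection and packing in turn. It doubles a minimum spanning tree
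to obtain a tour, at cost at most $2\OPT$. It then cuts the tour into
feasible pieces and joins each piece to the root. The second step is paid
for by the radial lower bound $R=\sum_v s_vd_v\le\OPT$, once for equal
demands and twice for arbitrary demands. The ratios are thus $3$ and $4$,
up to terms that vanish for large capacities. Jothi and
Raghavachari~\cite{jothi2005} improved both in the plane. To our knowledge,
neither constant has been improved in general metrics.

Can the ratios $3$ and $4$ be beaten without geometric assumptions? Must
indivisible demands cost a second copy of the radial bound? We beat both
ratios and reduce the second copy to one third of a copy.

\paragraph{The main result and the idea of its proof.}
Our Signed-Forest Cutting algorithm is a $7/3$-approximation for CMST. It
has a deterministic polynomial-time implementation
(Theorem~\ref{thm:deterministic}). With different parameters, its ratio
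is $2$ for equal demands.

The analysis follows an idea that Lu, Ren, and Liu~\cite{lu2026} used for
online bin packing with delay. They write the cost as an uncapacitated
clustering cost plus a charge for overflows. Their overflow bound contains
a negative term for every cluster. They move this term into the clustering
cost and choose the clustering rule to make the resulting signed cost
small. In their setting all bins have the same price, so all clusters save
the same amount. In CMST the price of a new line depends on where it
starts. We need a saving that reflects this price and is simple enough to
optimize.

Our clusters are trees $T_C$, each attached to the root and each with a
chosen client $h_C$, called its head. Such a tree yields a path from $h_C$
to $r$ of length at most $2c(T_C)-d_{h_C}$. Along the path we run a clock,
which advances by $\frac43s_v$ on entering client $v$ and by
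$\frac43s_v^2$ on leaving it. We cut wherever the clock crosses a randomly
shifted unit grid. The pieces are feasible because $1-s+s^2\ge3/4$ for
every $s$. The head is never entered, so the expected cost is at most
\[
 \underbrace{\sum_C\Bigl(2c(T_C)-d_{h_C}
     -\tfrac43s_{h_C}d_{h_C}\Bigr)}_{\text{signed forest cost}}
 \;+\;\tfrac43\sum_v(s_v+s_v^2)d_v .
\]
Matroid intersection minimizes the first sum exactly. Giving each subtree
of an optimal solution its best head shows that the minimum is at most
$2\OPT-\sum_v(s_v+\frac43s_v^2)d_v$. The quadratic terms cancel, and
$2\OPT+R/3$ remains.

\paragraph{Fractional bounds and further guarantees.}
The comparison extends from optimal trees to solutions of the relaxation
with fractional capacity cuts, although the algorithm solves no linear
program. The integrality gap of this relaxation is at most $7/3$, and it
is exactly $2$ for equal demands. If no demand exceeds $\beta\le1/2$, our
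ratio is $1+1/(1-\beta+\beta^2)$. The guarantees also hold with several
roots, with a fixed charge per line, and when every line must be a path.
Combining the algorithm with a Steiner tree approximation improves the
ratios for capacitated multicast tree routing.

\paragraph{A forest chosen with the demands in view.}
The reward for a head has two parts. The term $d_{h_C}$ records that a path
need not return from its head. The term $\frac43s_{h_C}d_{h_C}$ records that
the head's demand travels on a line that the cluster already owns. Only the
second term makes the forest depend on the demands. Without it, the ratio
can approach $3$ even when the paths are cut optimally
(Theorem~\ref{thm:blind}).

\paragraph{Related work.}
Jothi and Raghavachari~\cite{jothi2005} prove ratio $\gamma+2$ for CMST,
where $\gamma$ is the inverse Steiner ratio of the space. This equals $4$
in general metrics. They also prove ratio $2.9$ for equal demands in the
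$L_p$ plane. The offline problem in~\cite{lu2026} is the case of clients on
a line, all with the same cost of connection to the root, and the ratio
proved there for that case is $2$. Traub and Tr\"obst~\cite{traub2022}
obtain $2+2/7$ for capacitated cycle covering, which also has a uniform
opening cost.

The radial bound and the cutting of a tour at a shifted offset go back to
Haimovich and Rinnooy Kan~\cite{haimovich1985}. Blauth, Traub, and
Vygen~\cite{blauth2023} showed for vehicle routing that a cheaper tour can
be found when the radial bound is nearly tight. Our clock rate $4/3$ plays
the role of the reserved capacity in the tank method of Friggstad
et al.~\cite{friggstad2022}.

The construction closest to ours is due to Zhao and Xiao~\cite{zhao2026}.
For vehicle routing with stochastic demands, they use matroid parity to
find a forest whose components each have a root edge and a marked client,
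with a reward for the root distance of the marked clients. They obtain
ratios $2$ and $3$ for splittable and unsplittable deliveries, and show that
these are tight when the order of the clients is fixed before the demands
are seen. Section~\ref{sec:forests} is a version of their construction for
paths. In this version matroid intersection suffices; Rathinam and
Sengupta~\cite{rathinam2006} applied that tool earlier to paths between
depots and terminals. With the classical cutting rules, the reward $d_h$
already gives ratios $2$ and $3$ for CMST, so our equal-demand ratio is an
adaptation of the idea in~\cite{zhao2026}. The new ingredients here are the
quadratic clock and the demand-dependent reward, which together lower $3$
to $7/3$, and the comparison with the linear relaxation.

\paragraph{Organization.}
Section~\ref{sec:model} fixes notation, and Section~\ref{sec:forests}
solves the uncapacitated forest problem. Sections~\ref{sec:random}
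and~\ref{sec:deterministic} present the algorithm and remove its
randomness. Section~\ref{sec:lp} treats the relaxation and the lower
bounds. Section~\ref{sec:beyond} covers related network models. The
appendices contain one lower-bound construction and the multicast analysis.

\section{Preliminaries}
\label{sec:model}

An instance has a set $V$ of $n\ge1$ clients, a root $r\notin V$, demands
$s_v\in[0,1]$, and symmetric nonnegative costs $c$ on $V\cup\{r\}$ that
satisfy the triangle inequality. Distinct points may be at distance zero.
All numbers are rationals written in binary. We put $d_v=c(r,v)$ and
$d_r=0$. For a vector $a$ and a set $U$ of its indices, $a(U)$ denotes
$\sum_{u\in U}a_u$.

A \emph{branch} of a spanning tree of $V\cup\{r\}$ is a component left by
deleting $r$, together with its edge to $r$. The tree is feasible if the
clients of each branch have total demand at most one. Let $\OPT$ be the
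least cost of a feasible tree. If all demands equal $s>0$, replacing $s$ by
$1/\lfloor1/s\rfloor$ does not change the feasible trees. \emph{Equal
demands} will therefore mean $s_v=1/K$ for an integer $K$ given in the
input.

A feasible branch with client set $B$ costs at least
$\max_{v\in B}d_v\ge\sum_{v\in B}s_vd_v$. Summing over branches gives the
radial bound
\begin{equation}
 \label{eq:radial}
 R:=\sum_{v\in V}s_vd_v\le\OPT .
\end{equation}

We use three classical results of Edmonds; proofs can be found
in~\cite{schrijver2003}.
\begin{enumerate}
\item[(M1)] For two matroids with polynomial-time independence tests, a
 common independent set of maximum rational weight can be found in
 polynomial time.
\item[(M2)] A vector in the independent-set polytopes of two matroids is a
 convex combination of incidence vectors of common independent sets.
\item[(M3)] The independent-set polytope of a graphic matroid consists of
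 the nonnegative edge vectors that put total value at most $|W|-1$ on the
 edges inside each nonempty vertex set $W$.
\end{enumerate}

\section{Marked Forests without Capacity}
\label{sec:forests}

A tree can be traversed for less than twice its cost if the traversal
starts far from the root.

\begin{lemma}[Head-to-root path]
 \label{lem:path}
 Let $T$ be a tree containing $r$, let $U$ be a set of clients in $T$, and
 let $h\in U$. In polynomial time one can find a path on $U\cup\{r\}$ that
 starts at $h$, ends at $r$, and costs at most $2c(T)-d_h$.
\end{lemma}

\begin{proof}
 Double every edge of $T$ outside its $h$--$r$ path. That path costs at
 least $d_h$, so the resulting multigraph costs at most $2c(T)-d_h$. It is
 connected, and only $h$ and $r$ have odd degree. Take an Euler trail from
 $h$ to $r$. Keep the first visit to each client of $U$ and the final visit
 to $r$, and shortcut all other visits.
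\end{proof}

A \emph{marked forest} $\mathcal F$ is a forest with vertex set $V$ in
which each component $C$ has a \emph{gateway} $b_C\in C$ and a \emph{head}
$h_C\in C$. The two may coincide. We call the components \emph{clusters},
and we place no bound on their demand. Let $T_C$ be the tree on $C$
together with the edge $rb_C$. Given rational rewards $\pi_v\ge0$, define
the signed cost and its minimum by
\begin{equation}
 \label{eq:signed}
 \Phi_\pi(\mathcal F)=\sum_C\bigl(2c(T_C)-\pi_{h_C}\bigr),
 \qquad
 \Phi_\pi^*=\min_{\mathcal F}\Phi_\pi(\mathcal F).
\end{equation}

\begin{lemma}[Exact minimization]
 \label{lem:matroid}
 A marked forest of signed cost $\Phi^*_\pi$ can be computed in polynomial
 time.
\end{lemma}

\begin{proof}
 Let $E$ be the set of unordered pairs of clients. Let
 $G=\{v^{\mathrm g}:v\in V\}$ and $H=\{v^{\mathrm h}:v\in V\}$ be two
 disjoint copies of $V$. We define two matroids on $E\cup G\cup H$. The
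 first is the direct sum of the graphic matroid on $E\cup G$, in which
 $v^{\mathrm g}$ stands for the edge $rv$, and the free matroid on $H$. The
 second is defined in the same way with $G$ and $H$ exchanged.

 A common independent set $I$ has at most $n$ elements in $E\cup G$ and at
 most $n$ in $E\cup H$. Call $I$ \emph{full} if both numbers equal $n$.
 This holds exactly when $I\cap(E\cup G)$ and $I\cap(E\cup H)$ are both
 spanning trees of $V\cup\{r\}$. Equivalently, $I\cap E$ is a forest, and
 each of its components has exactly one element of $I\cap G$ and one of
 $I\cap H$. Full sets thus correspond to marked forests. With the weights
 \begin{equation}
  \label{eq:weights}
  w(uv)=2c(u,v),\qquad w(v^{\mathrm g})=2d_v,\qquad
  w(v^{\mathrm h})=-\pi_v,
 \end{equation}
 the weight of a full set is its signed cost.

 A full set exists, namely $G\cup H$. Put $\Lambda=1+\sum_e|w(e)|$, and use
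 (M1) to maximize the linear function
 \[
  \Lambda\,|I\cap(E\cup G)|+\Lambda\,|I\cap(E\cup H)|-w(I).
 \]
 Any two sets differ in weight $w$ by less than $\Lambda$. The maximizer is
 therefore full and has least weight among full sets.
\end{proof}

Capacity enters only when this minimum is compared with a feasible tree.

\begin{lemma}[Reward of a feasible tree]
 \label{lem:compare}
 For all nonnegative rewards,
 \begin{equation}
  \label{eq:compare}
  \Phi^*_\pi\le2\OPT-\sum_{v\in V}s_v\pi_v .
 \end{equation}
\end{lemma}

\begin{proof}
 Take the branches of an optimal tree as clusters, with the neighbors of
 $r$ as gateways. In a branch with client set $B$, choose a client of
 largest reward as head. Since $s(B)\le1$, its reward is at least
 $\sum_{v\in B}s_v\pi_v$. Sum over the branches.
\end{proof}

\section{Random Cuts with Indivisible Demands}
\label{sec:random}

We now choose the rewards and the cutting rule together. After stating the
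algorithm, we bound the cost of its cuts and identify a saving at each
head. We then add that saving to the cost of the paths.

Give each client an \emph{entry charge} $\ell_v$ and an \emph{exit charge}
$q_v$, defined by
\begin{equation}
 \label{eq:charges}
 \ell_v=\tfrac43s_v,\qquad q_v=\tfrac43s_v^2 .
\end{equation}
Besides nonnegativity, the analysis uses only the following two properties,
with $\theta=1/3$:
\begin{align}
 q_u+\ell(U\setminus\{u\})&\ge1
   &&\text{whenever $u\in U\subseteq V$ and $s(U)>1$},
   \label{eq:safe}\\
 \ell_v+q_v-s_v(1+\ell_v)&\le\theta s_v
   &&\text{for every $v\in V$}.
   \label{eq:cheap}
\end{align}
For~\eqref{eq:safe}, the bound $s(U\setminus\{u\})>1-s_u$ gives
\[
 q_u+\ell(U\setminus\{u\})\ge\tfrac43(s_u^2+1-s_u)
 =1+\tfrac43\bigl(s_u-\tfrac12\bigr)^2\ge1 .
\]
The left side of~\eqref{eq:cheap} is
$\frac43s_v+\frac43s_v^2-s_v-\frac43s_v^2=s_v/3$.

\begin{algorithm}[H]
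 \caption{Signed-Forest Cutting}
 \label{alg:main}
 \begin{algorithmic}[1]
  \State set $\pi_v\gets(1+\ell_v)d_v$ for every client $v$
  \State compute a marked forest of signed cost $\Phi^*_\pi$
  \State draw one offset $X$ uniformly from $(0,1]$
  \For{each cluster $C$}
   \State apply Lemma~\ref{lem:path} to $T_C$ to get a path
     $v_1,\ldots,v_m,r$ on $C\cup\{r\}$ with $v_1=h_C$
   \State $t_1\gets0$
   \For{$j=1,\ldots,m-1$}
    \State $t_{j+1}\gets t_j+q_{v_j}+\ell_{v_{j+1}}$
    \If{$\lfloor t_{j+1}-X\rfloor\ne\lfloor t_j-X\rfloor$}
     \State cut gap $j$: replace the edge $v_jv_{j+1}$ by the edge $v_jr$
    \EndIf
   \EndFor
  \EndFor
  \State \Return the union of the resulting paths
 \end{algorithmic}
\end{algorithm}

The output consists of paths that end at $r$ and partition the clients, so
it is a spanning tree. Consider one of its branches, with clients
$v_i,\ldots,v_j$. No gap between them is cut. Hence
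$\lfloor t_i-X\rfloor=\lfloor t_j-X\rfloor$, and
\[
 q_{v_i}+\ell_{v_{i+1}}+\cdots+\ell_{v_j}\le t_j-t_i<1
 \qquad\text{if } j>i .
\]
By~\eqref{eq:safe}, the branch has demand at most one. A branch with a
single client is also feasible. The output is thus feasible for every $X$.

\subsection{Separating the paths from the cuts}

Let $P$ be the total cost of the paths before cutting, and let $Q_X$ be the
total change in cost caused by the cuts. For every offset,
\begin{equation}
 \label{eq:decomposition}
 \ALG_X=P+Q_X,
 \qquad
 P\le\sum_C\bigl(2c(T_C)-d_{h_C}\bigr),
\end{equation}
where the inequality is Lemma~\ref{lem:path}.

Fix a cluster $C$ with path $v_1,\ldots,v_m,r$. Cutting gap $j$ changes the
cost by
\[
 d_{v_j}-c(v_j,v_{j+1})\le\min\{d_{v_j},d_{v_{j+1}}\}.
\]
The bound by $d_{v_j}$ holds because costs are nonnegative, and the bound
by $d_{v_{j+1}}$ is the triangle inequality. The gap is cut exactly when
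$(t_j,t_{j+1}]$ contains a point of $X+\mathbb Z$. This has probability at
most $t_{j+1}-t_j$. The expected change at gap $j$ is therefore at most
\[
 (q_{v_j}+\ell_{v_{j+1}})\min\{d_{v_j},d_{v_{j+1}}\}
 \le q_{v_j}d_{v_j}+\ell_{v_{j+1}}d_{v_{j+1}} .
\]
In the sum over $j=1,\ldots,m-1$, each charge of each client occurs at most
once, and the entry charge of the head $v_1$ does not occur. Summing over
all clusters gives
\begin{equation}
 \label{eq:cuts}
 \E[Q_X]\le\sum_{v\in V}(\ell_v+q_v)d_v-S,
 \qquad\text{where } S=\sum_C\ell_{h_C}d_{h_C}.
\end{equation}

\subsection{The signed forest cost}

The sum over clients in~\eqref{eq:cuts} is the same for all forests. The
saving $S$ depends on the forest, so we combine it with $P$. The rewards
$\pi_v=(1+\ell_v)d_v$ were chosen for this step.
By~\eqref{eq:decomposition} and Lemma~\ref{lem:compare},
\begin{equation}
 \label{eq:signed-bound}
 P-S\le\sum_C\bigl(2c(T_C)-(1+\ell_{h_C})d_{h_C}\bigr)
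 =\Phi^*_\pi
 \le2\OPT-\sum_{v\in V}s_v(1+\ell_v)d_v .
\end{equation}

\begin{theorem}[Main approximation bound]
 \label{thm:main}
 Signed-Forest Cutting always returns a feasible tree, and
 \[
  \E[\ALG_X]\le2\OPT+\tfrac13R\le\tfrac73\OPT .
 \]
 More generally, any nonnegative charges satisfying~\eqref{eq:safe}
 and~\eqref{eq:cheap} give a feasible tree of expected cost at most
 $2\OPT+\theta R$.
\end{theorem}

\begin{proof}
 Feasibility was shown above. Equations~\eqref{eq:decomposition}
 and~\eqref{eq:cuts}, together with $P-S\le\Phi^*_\pi$, give
 \begin{equation}
  \label{eq:master}
  \E[\ALG_X]\le\Phi^*_\pi+\sum_{v\in V}(\ell_v+q_v)d_v .
 \end{equation}
 Insert the last bound in~\eqref{eq:signed-bound} and
 apply~\eqref{eq:cheap} to obtain
 \[
  \E[\ALG_X]\le2\OPT+\sum_{v\in V}\bigl(\ell_v+q_v-s_v(1+\ell_v)\bigr)d_v
  \le2\OPT+\theta R .
 \]
 The charges~\eqref{eq:charges} have $\theta=1/3$, and $R\le\OPT$
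 by~\eqref{eq:radial}.
\end{proof}

\begin{remark}
 The form of the exit charge comes from Lemma~\ref{lem:compare}. There,
 client $v$ contributes an $s_v$ fraction of its reward. A saving that is
 linear in $s_v$ at the heads can therefore pay for a charge that is
 quadratic in $s_v$ at every client.
\end{remark}

\section{A Deterministic Offset}
\label{sec:deterministic}

The forest, the paths, and the clock values are all fixed before the
offset is used. Only a few offsets lead to different trees.

\begin{theorem}
 \label{thm:deterministic}
 Metric CMST has a deterministic polynomial-time approximation algorithm
 with ratio
 \begin{enumerate}
  \item[(a)] $7/3$ for arbitrary demands;
  \item[(b)] $1+1/(1-\beta+\beta^2)$ if the largest demand is
   $\beta\le1/2$;
  \item[(c)] $2$ for equal demands.
 \end{enumerate}
\end{theorem}

\begin{proof}
 Let $Z$ consist of the number $1$ and the nonzero fractional parts of all
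 clock values. Then $|Z|\le n$, since every head has clock value zero. For
 $X\in(0,1]$, the value $\lfloor t-X\rfloor$ is $\lfloor t\rfloor$ if $X$
 is at most the fractional part of $t$, and it is $\lfloor t\rfloor-1$
 otherwise. Thus $X$ produces the same tree as the least element of $Z$
 that is at least $X$. We try every offset in $Z$ and return the cheapest
 tree. Its cost $\ALG$ is at most $\E[\ALG_X]$. The running time is
 polynomial by Lemmas~\ref{lem:path} and~\ref{lem:matroid}.
 Theorem~\ref{thm:main} now gives (a).

 For (b), put $\alpha=1/(1-\beta+\beta^2)$, and take $\ell_v=\alpha s_v$
 and $q_v=\alpha s_v^2$. The function $1-s+s^2$ decreases on $[0,1/2]$.
 Hence the left side of~\eqref{eq:safe} is at least
 $\alpha(1-s_u+s_u^2)\ge1$. Property~\eqref{eq:cheap} holds with equality
 for $\theta=\alpha-1\ge0$.

 For (c), take $\ell_v=1/K$ and $q_v=0$. A set of demand greater than one
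 has at least $K+1$ clients, which gives~\eqref{eq:safe}. The left side
 of~\eqref{eq:cheap} is $-1/K^2$, so we may take $\theta=0$.
\end{proof}

\section{The Fractional Baseline and Lower Bounds}
\label{sec:lp}

This section replaces $\OPT$ by the value of a linear relaxation and then
examines the limits of the guarantees. Introduce an arc $(u,v)$ for every
$u\in V\cup\{r\}$ and $v\in V\setminus\{u\}$, and write $\delta^-(U)$ for
the arcs entering $U\subseteq V$. Let $\LP$ be the minimum of
$c(x)=\sum_{(u,v)}c(u,v)x_{uv}$ over all $x\ge0$ with
\begin{equation}
 \label{eq:lp}
 x(\delta^-(\{v\}))=1\quad(v\in V),\qquad
 x(\delta^-(U))\ge\max\{1,s(U)\}\quad(\varnothing\ne U\subseteq V).
\end{equation}
A feasible tree, oriented away from $r$, satisfies these constraints. Each
component of its restriction to $U$ is entered by one arc, and it lies in
one branch and so has demand at most one.

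\begin{lemma}[Reward of a fractional tree]
 \label{lem:fractional}
 We have $R\le\LP$. For all nonnegative rewards,
 $\Phi^*_\pi\le2\LP-\sum_vs_v\pi_v$.
\end{lemma}

\begin{proof}
 Let $x$ be optimal and put $f(U)=x(\delta^-(U))$. With
 $U_t=\{v\in V:d_v>t\}$,
 \[
  R=\int_0^\infty s(U_t)\,dt\le\int_0^\infty f(U_t)\,dt
  =\sum_{(u,v)}x_{uv}\max\{0,d_v-d_u\}\le c(x).
 \]

 We next choose fractional heads. The cut function $f$ is submodular, and
 $s(U)\le f(U)$ for all $U\subseteq V$. Let $z\ge s$ be a coordinatewise
 maximal vector with $z(U)\le f(U)$ for all $U$. It exists because
 $z_v\le f(\{v\})=1$. Call $U$ tight if $z(U)=f(U)$. By maximality, every
 client lies in a tight set. If $U$ and $U'$ are tight, then
 \[
  z(U\cup U')+z(U\cap U')=f(U)+f(U')\ge f(U\cup U')+f(U\cap U'),
 \]
 so $U\cup U'$ is tight as well. Hence $z(V)=f(V)$.

 On the ground set of Lemma~\ref{lem:matroid}, define
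 \[
  y(uv)=x_{uv}+x_{vu},\qquad y(v^{\mathrm g})=x_{rv},\qquad
  y(v^{\mathrm h})=z_v .
 \]
 Let $U\subseteq V$ be nonempty. By the degree equations, the client pairs
 inside $U$ have total value $|U|-f(U)$, which is at most $|U|-1$. Both
 $\sum_{v\in U}x_{rv}$ and $z(U)$ are at most $f(U)$, with equality when
 $U=V$. So in each of the two graphs, the edges inside $U\cup\{r\}$ have
 total value at most $|U|$, with equality when $U=V$. The values on $G$
 and $H$ lie in $[0,1]$. By (M3), the vector $y$ belongs to both matroid
 polytopes, and $y(E\cup G)=y(E\cup H)=n$.

 By (M2), $y$ is a convex combination of common independent sets. No such
 set has more than $n$ elements in $E\cup G$ or in $E\cup H$, so all sets
 in the combination are full. Using the weights~\eqref{eq:weights},
 \[
  \Phi^*_\pi\le\sum_ew(e)y(e)=2c(x)-\sum_vz_v\pi_v
  \le2\LP-\sum_vs_v\pi_v . \qedhere
 \]
\end{proof}

\begin{theorem}
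 \label{thm:gap}
 The three ratios of Theorem~\ref{thm:deterministic} hold relative to
 $\LP$. The integrality gap of~\eqref{eq:lp} is exactly $2$ for equal
 demands, and it lies between $2$ and $7/3$ for arbitrary demands.
\end{theorem}

\begin{proof}
 Insert Lemma~\ref{lem:fractional} into~\eqref{eq:master} and
 apply~\eqref{eq:cheap}. This gives $\ALG\le2\LP+\theta R\le(2+\theta)\LP$.

 For the lower bound, place $K+1$ clients of demand $1/K$ at one point, at
 distance one from $r$. Then $\OPT=2$. Set $x_{rv}=1/K$, and set
 $x_{uv}=(K-1)/K^2$ for distinct clients $u,v$. A set of $m$ clients is
 entered by total value
 \[
  \frac mK+m(K+1-m)\frac{K-1}{K^2}.
 \]
 This value is always at least $m/K$, and it equals one for $m=1$. For
 $1\le m\le K$ it is at least one, since $m(K+1-m)\ge K$. Thus $x$ is
 feasible and $\LP\le(K+1)/K$. Let $K\to\infty$.
\end{proof}

Placing all clients at one point at distance one from $r$ also shows that
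CMST contains bin packing. It is NP-hard to decide whether two bins
suffice, by reduction from Partition. Hence no polynomial-time algorithm
has ratio below $3/2$ for arbitrary demands unless $\mathrm P=\mathrm{NP}$.

Our last lower bound concerns the forest obtained when the saving $S$ is
left out of the objective. Its proof is in Appendix~\ref{app:blind}.

\begin{theorem}
 \label{thm:blind}
 For every $\eta>0$ there are an instance and a marked forest, optimal for
 the rewards $\pi_v=d_v$, with the following property. Every feasible tree
 obtained by cutting the forest's head-to-root paths into consecutive
 pieces costs at least $(3-\eta)\OPT$.
\end{theorem}

\section{Beyond the Basic Tree Model}
\label{sec:beyond}

The algorithm returns disjoint paths, while its analysis allows the optimum
to use arbitrary trees. This leaves room to change the network model in
either direction. Table~\ref{tab:summary} lists the resulting ratios next
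to the best earlier ones known to us.

\begin{table}[ht]
 \centering
 \small
 \begin{tabular}{@{}lll@{}}
  \toprule
  Demands & Earlier ratio & This paper\\
  \midrule
  \multicolumn{3}{@{}l}{\textbf{A. Capacitated minimum spanning tree}}\\
  Arbitrary & $4$ \cite{altinkemer1988} & $7/3$\\
  Equal & $3$ \cite{altinkemer1988} & $2$\\
  \midrule
  \multicolumn{3}{@{}l}{\textbf{B. Capacitated multicast tree routing}}\\
  Arbitrary & $2+\rho\approx3.39$ (tree splitting)
    & $(24+5\rho)/11<2.82$\\
  Equal & $8/5+5\rho/4\approx3.33$ \cite{cai2008} & $2+\rho/2<2.70$\\
  \bottomrule
 \end{tabular}
 \caption{Polynomial-time ratios in general metrics, with the capacity part
 of the input. Here $\rho$ is the approximation ratio for Steiner tree. The
 numerical values use $\rho=\ln4+\varepsilon$~\cite{byrka2013} with small
 $\varepsilon>0$.}
 \label{tab:summary}
\end{table}

\paragraph{Open routes.}
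In open vehicle routing with an unlimited fleet, every branch must be a
path with one end at $r$. Our output has this form, and the optimum of this
more restrictive problem is at least $\OPT$. All ratios in
Theorem~\ref{thm:deterministic} therefore apply to it.

\paragraph{Several roots and fixed charges.}
Suppose the clients form a metric space, and attaching a branch at client
$v$ costs $d_v\ge0$, where $|d_u-d_v|\le c(u,v)$. For example, $d_v$ may be
a fixed charge plus the distance to the nearest of several roots. The costs
$c'(r,v)=d_v$ and $c'(u,v)=\min\{c(u,v),d_u+d_v\}$ satisfy the triangle
inequality, and the optimum under $c'$ is no larger than the original one.
Run the algorithm with $c'$. If its tree has an edge from a parent $u$ to a
child $v$ with $c'(u,v)=d_u+d_v$, replace that edge by $rv$. This keeps the
tree feasible and does not raise its cost. After all replacements, every
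edge has its original cost. Theorem~\ref{thm:deterministic} thus holds in
this model too.

\paragraph{Overlapping Steiner trees.}
In capacitated multicast tree routing, each group of clients buys its own
Steiner tree to the root. Trees may pass through other groups' clients and
through additional points. Comparing a marked forest with such a solution
requires one more doubling, but the comparison also gains a larger multiple
of $R$. Our algorithm is then good when $R$ is large, and splitting a single
Steiner tree is good when $R$ is small. Appendix~\ref{app:steiner} shows
that the cheaper of the two solutions has the ratios in Panel~B.

\section{Conclusion and Open Questions}
\label{sec:conclusion}

When a path is cut into feasible branches, its first client can be spared
an entry charge. This saving depends on one marked client per cluster, so
matroid intersection can optimize it together with the length of the
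forest. It pays for the quadratic exit charges and gives ratio $7/3$ for
metric CMST.

\paragraph{Arbitrary demands.}
Assuming $\mathrm P\ne\mathrm{NP}$, the best polynomial-time ratio lies
between $3/2$ and $7/3$. The gap of~\eqref{eq:lp} lies between $2$ and
$7/3$. We do not know whether our analysis is tight. By
Theorem~\ref{thm:main}, an instance on which the algorithm approaches $7/3$
must have $R$ close to $\OPT$.

\paragraph{Equal demands.}
By Theorem~\ref{thm:gap}, a constant below $2$ requires a stronger lower
bound than~\eqref{eq:lp}. One candidate replaces $s(U)$ by
$\lceil s(U)\rceil$. It would also be useful to find an algorithm that
profits from branching, which our output never uses.

\paragraph{Steiner vertices.}
The multicast bounds lose a factor by shortcutting Steiner vertices before
the forest is optimized. An approximation for the signed forest problem
that uses such vertices directly could reduce this loss.

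\appendix

\section{Deferred Proof for Rewards that Ignore Demands}
\label{app:blind}

\begin{proof}[Proof of Theorem~\ref{thm:blind}]
 Fix $k\ge2$ and put $\varepsilon=1/(6k)$. Join $r$ to a point $p$ by $k$
 internally disjoint arms, each consisting of $k$ edges of length $1/k$.
 Use the shortest-path metric. Each internal vertex of an arm is a client
 of demand zero. At $p$, place $2k$ large clients of demand
 $1/2-\varepsilon$ and $2k$ small clients of demand $3\varepsilon$.

 Each arm forms a feasible branch of cost one together with two large
 clients. One further branch of cost one takes all the small clients.
 Hence $\OPT\le k+1$.

 Every cluster of a marked forest satisfies $c(T_C)\ge d_{h_C}$. For
 $\pi=d$, the signed cost is therefore at least $\sum_Cc(T_C)$. These trees
 together connect $k(k-1)+2$ locations at mutual distance at least $1/k$.
 Thus $\Phi^*_\pi\ge(k^2-k+1)/k$.

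 Now form one cluster from each arm. Extend the first arm by a path of
 length zero through all clients at $p$, alternating between large and
 small. In each cluster, let the end adjacent to $r$ be the gateway and the
 other end the head. The signed cost is $1+(k-1)^2/k=(k^2-k+1)/k$, so this
 marked forest is optimal. Its trees are already head-to-root paths.

 A consecutive piece containing two large clients also contains a small
 one, and so has demand at least $1+\varepsilon$. A feasible cutting
 therefore has at least $2k$ branches with a client at $p$, each of cost at
 least one. Each of the other $k-1$ arms contributes at least $(k-1)/k$.
 The ratio to $\OPT$ is at least
 \[
  \frac{2k+(k-1)^2/k}{k+1},
 \]
 which tends to $3$ as $k\to\infty$.
\end{proof}

\section{Extension to Multicast Tree Routing}
\label{app:steiner}

Let the finite metric space contain $V\cup\{r\}$ and possibly further
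points. A solution partitions $V$ into groups of demand at most one and
chooses, for each group, a tree containing the group and $r$. The trees may
overlap, and each pays for all its edges. Let $\OPTS$ be the least total
cost. Assume a polynomial-time $\rho$-approximation for the Steiner tree
problem.

The following tree-splitting bound is standard; see, for
example,~\cite{hassin2004}. We include a proof to keep the dependence on
$R$ explicit.

\begin{lemma}[Tree splitting]
 \label{lem:split}
 A solution of cost at most $\rho\OPTS+2R$ can be found in polynomial time.
\end{lemma}

\begin{proof}
 Connect each client with $s_v>1/2$ directly to $r$, at cost
 $d_v\le2s_vd_v$. The trees of an optimal solution have a connected union.
 We can therefore compute a Steiner tree for $V\cup\{r\}$ of cost at most
 $\rho\OPTS$. Root it at $r$. Using edges of length zero, move each
 unserved client to a new leaf and arrange that every vertex has at most
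 two children.

 While the unserved demand exceeds $1/2$, choose a deepest vertex $u$ whose
 subtree has demand greater than $1/2$. It is not a leaf, and the subtree
 of each child has demand at most $1/2$. The set $B$ of unserved clients
 below $u$ thus satisfies $1/2<s(B)\le1$. Serve $B$ by this subtree and an
 edge from $r$ to its nearest client in $B$. That edge costs at most
 $2\sum_{v\in B}s_vd_v$. Delete everything below $u$. At the end, serve the
 last clients by the remaining tree.

 Each edge of the Steiner tree is used at most once, and the added edges
 cost at most $2R$ in total. Each group is connected to $r$, and its edges
 can be pruned to a tree.
\end{proof}

\begin{theorem}
 \label{thm:steiner}
 Capacitated multicast tree routing has a polynomial-time approximation
 with ratio $(24+5\rho)/11$ for arbitrary demands and $2+\rho/2$ for equal
 demands.
\end{theorem}

\begin{proof}
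 Run the deterministic algorithm on $V\cup\{r\}$, with $\theta=1/3$ for
 arbitrary demands and $\theta=0$ for equal demands. Its branches form a
 valid multicast solution.

 To bound $\Phi^*_\pi$, consider a group $B$ of an optimal solution and its
 tree $T_B$. Choose $h\in B$ to maximize $2d_h+\pi_h$.
 Lemma~\ref{lem:path}, applied in the larger metric space, gives a path on
 $B\cup\{r\}$ from $h$ to $r$ of cost at most $2c(T_B)-d_h$. Regard this
 path as a cluster with head $h$. Since $s(B)\le1$, its signed cost is at
 most
 \[
  4c(T_B)-(2d_h+\pi_h)\le4c(T_B)-\sum_{v\in B}s_v(2d_v+\pi_v).
 \]
 Summing over the groups gives
 $\Phi^*_\pi\le4\OPTS-2R-\sum_vs_v\pi_v$. By~\eqref{eq:master}
 and~\eqref{eq:cheap},
 \[
  \ALG\le4\OPTS-(2-\theta)R .
 \]
 Return the cheaper of this solution and the one from
 Lemma~\ref{lem:split}. Averaging their bounds with weights $2/(4-\theta)$
 and $(2-\theta)/(4-\theta)$ eliminates $R$ and leaves
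 \[
  \frac{8+(2-\theta)\rho}{4-\theta}\,\OPTS .
 \]
 Substituting $\theta=1/3$ and $\theta=0$ gives the two ratios.
\end{proof}

\section*{Disclosure of AI Use}
An AI system developed the arguments and wrote this manuscript. No claim
rests on computer experiments.

\end{document}
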